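\documentclass[11pt]{article}
\usepackage{fullpage,parskip,amsmath,amssymb,amsthm,xspace}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\eps}{\epsilon}
\newcommand{\hG}{\widehat G}
\newcommand{\hx}{\widehat x}
\newcommand{\hc}{\widehat c}
\newcommand{\gsndp}{\textsc{GroupSNDP}\xspace}

\title{Sparse Covers Meet Randomized Rounding: New Algorithms for Vertex-Connectivity Group Steiner Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In group survivable network design, each request names two vertex sets and asks for up to $k$ disjoint paths between them. We give a polynomial-time $k\cdot\mathrm{polylog}$ approximation for \emph{vertex}-disjoint paths in graphs with edge costs. No polynomial-time polylogarithmic approximation was known, even for $k=2$ and a common root. If we may deliver a $(1-\eps)$ fraction of each requirement, the ratio drops to $\mathrm{polylog}/\eps$, with no dependence on $k$. Both algorithms work \emph{online}, with requests in adversarial order.

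Both results follow from one rounding theorem. At a loss of $f\cdot\mathrm{polylog}$, a fractional solution can be rounded online so that a unit flow between two sets that survives $f$ vertex failures yields a path that survives them too. The proof combines sparse covers that have low-degree spines with randomized rounding on trees.
\end{abstract}

\section{Introduction}

The Group Steiner Tree problem asks for a cheapest subgraph that joins a root to some vertex of each of several vertex sets, called \emph{groups}. Set Connectivity, or Group Steiner Forest, drops the root: a request is a pair of groups $(S,T)$, and asks for one $S$--$T$ path. With edge costs, both problems have polylogarithmic approximations \cite{GKR00,CEGS11}. They also have polylogarithmic competitive ratios when requests arrive one at a time and purchases are final \cite{AAA06,NPS11}.

A network that must survive failures needs several disjoint paths per request. For \emph{edge}-disjoint paths, a line of work \cite{KKN12,GKR10,CGL15} led to the approximation of Chen, Laekhanukit, Liao and Zhang \cite{CLLZ22}, whose ratio is polylogarithmic times a polynomial in the largest requirement $k$. For \emph{vertex}-disjoint paths, much less is known. Even for $k=2$ and a common root, the known polynomial-time ratios are polynomial in the input size \cite{KKN12,GL17}. Polylogarithmic ratios have required quasi-polynomial time \cite{GL17} or small treewidth \cite{CDE18}. The obstacle is that algorithms for groups work on trees. A failed edge cuts a tree into two pieces, but a failed vertex can cut it into arbitrarily many.

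Koutsoutis, Lerner, Levin and Yu \cite{KLLY26} recently dealt with a related obstacle for vertices that carry costs. The edge-weighted analysis of Steiner Forest breaks at shortcut vertices that many terminals share. They let a fractional solution decide which of those to buy, and the edge-weighted argument handles the rest. We follow the same plan for vertices that can fail.

\subsection{Our Results}

In \gsndp we are given an undirected graph $G=(V,E)$ with edge costs $c_e\ge 0$. A request $(S,T,W,r)$ consists of disjoint groups $S,T\subseteq V$, a set $W\subseteq V$, and an integer $1\le r\le k$. It asks for $r$ paths from $S$ to $T$, no two of which share an edge or a vertex of $W$. Taking $W=V\setminus(S\cup T)$ gives internally vertex-disjoint paths, and $W=V$ gives fully disjoint paths. Edge and element connectivity are also special cases. Online, only $G$ is known in advance, and the requests are chosen by an oblivious adversary. Let $N$ be the total number of vertices, edges and requests.

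\begin{theorem}\label{thm:main}
Online \gsndp has a randomized polynomial-time $O(k\log^{19}N)$-competitive algorithm.
\end{theorem}

To our knowledge, this is the first polynomial-time polylogarithmic guarantee for vertex connectivity between groups in general graphs, even offline and for $k=2$. Under standard complexity assumptions, a factor $k^{\Omega(1)}$ is unavoidable \cite{KKL04,CCK08}, and so is a nearly squared logarithm when $k=1$ \cite{HK03}. Our second result shows that the dependence on $k$ comes entirely from the last few paths of each request.

\begin{theorem}\label{thm:slack}
For every $\eps\in(0,1)$, there is a randomized polynomial-time online algorithm that gives each request $\lceil(1-\eps)r\rceil$ paths. Its expected cost is $O(\eps^{-1}\log^{20}N)$ times the optimum for the full requirements.
\end{theorem}

Hajiaghayi and Seddighin \cite{HS26} recently proved a bound of this kind for edge connectivity between single vertices. For groups, the earlier bicriteria algorithm of \cite{CGL15} is offline, treats edge connectivity, and loses a logarithmic factor in the number of paths.

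Both theorems rest on a rounding scheme that never looks at the requests.

\begin{theorem}\label{thm:round}
Let $G$ be a simple graph with $n$ vertices and edge costs in $[1,n^3]$, and let $1\le f\le 2n$. There is a randomized polynomial-time online algorithm that reads any fixed sequence $0\le x^1\le x^2\le\cdots$ in $\mathbb{R}^E$ and maintains edge sets $F^1\subseteq F^2\subseteq\cdots$ such that, for every $t$:
\begin{enumerate}
\item $\E[c(F^t)]=O(f\log^{18}(n+t))\cdot c^\top x^t$.
\item For any fixed disjoint $S,T\subseteq V$, the following holds with probability at least $1-(t+1)^{-2}$. For every $Z\subseteq V$ with $|Z|\le f$, if the capacities $x^t$ admit a unit $S$--$T$ flow in $G-Z$, then $F^t-Z$ contains an $S$--$T$ path.
\end{enumerate}
\end{theorem}

The factor $f$ is necessary. Join two vertices by $2f$ disjoint paths, each with two edges of unit cost, and put $x_e=1/f$ everywhere. Then $c^\top x=4$, but an integral solution needs $f+1$ of the paths. We have not optimized the powers of the logarithm.

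\subsection{Techniques and Overview}

We start in Section~\ref{sec:warmup} with the case of no failures. There, one round of tree rounding connects any given pair of fractionally connected sets with inverse polylogarithmic probability. So $K\cdot\mathrm{polylog}$ rounds handle $2^K$ pairs at once. Our goal is to express survival under $f$ failures by $2^{f\cdot\mathrm{polylog}}$ such pairs, all in one auxiliary graph that is fixed in advance.

Section~\ref{sec:failures} builds this graph from a family of \emph{regions}. Each vertex lies in few regions. Each region contains a shallow tree of low degree, its \emph{spine}. Every short path lies in some region and touches the spine of that region. Failures therefore affect few regions, and they cut the spines of those regions into few pieces. We represent each piece by one vertex, a \emph{port}. Now follow a path that avoids the failures. Locally, it either stays in a region without failures or passes close to a port. So we can cut it into port-to-port hops, each of which runs through a single intact region. It is then enough to connect the two sides of every bipartition of the ports.

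The remaining difficulty is to pay for the detours from the path to the ports, which we call \emph{legs}. Legs must be chosen before the failures are known, and many of them may enter a spine through one vertex that later fails. Such a vertex plays the role of a shortcut vertex in \cite{KLLY26}. We cap the fractional load that may enter a spine at any vertex, so that $f$ failures destroy at most half of the flow. When a vertex reaches the cap, we buy its path in the spine outright. From then on, a flow path through that vertex needs no detour.

Section~\ref{sec:online} combines the rounding with an online LP solver. Theorem~\ref{thm:slack} follows because giving up $\eps r$ paths lets us divide the fractional solution by $\eps r$. This cancels the linear loss in Theorem~\ref{thm:round}.

\subsection{Related Work}

When all groups are single vertices, Chuzhoy and Khanna \cite{CK09} give an offline $O(k^3\log n)$ approximation for vertex connectivity. Online, Gupta, Krishnaswamy and Ravi \cite{GKR12} achieve $O(k\log^3n)$ for edge connectivity. For vertex connectivity online, Naor, Panigrahi and Singh \cite{NPS11} give a single-source bicriteria algorithm. Long, Mahabadi and Tarnawski \cite{LMT26} handle $k\le 2$, as well as augmentation by one of a highly connected graph. They ask for a $\mathrm{poly}(k,\log n)$ ratio for arbitrary pairs, which is the singleton case of Theorem~\ref{thm:main}. Our large powers of the logarithm mean that we do not improve on \cite{GKR12,HS26,LMT26} in the settings they treat.

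Several of our ingredients come from earlier work. Buying a backbone and taking a union bound over failure sets is the strategy of \cite{GKR12}, and related arguments appear in \cite{CLLZ22,CJ24}. Section~\ref{sec:warmup} is an online version of the oblivious rounding of Chalermsook, Grandoni and Laekhanukit \cite{CGL15}, which builds on \cite{GKR00}. The online LP solver is standard \cite{AAA06,BN09}.

Our regions combine the sparse covers of Awerbuch and Peleg \cite{AP90} with the idea behind the low-degree hierarchy of Duan and Pettie \cite{DP20}. Related hierarchies, including ones that respect distances, are used in data structures for vertex failures \cite{DGR21,PPP24,Lon26}. We give a direct construction of the version we need.

\section{Preliminaries}\label{sec:prelims}

\paragraph{Failures.}
By Menger's theorem, $F\subseteq E$ provides $r$ paths for $(S,T,W)$ if and only if $F-Z$ has a path from $S\setminus Z$ to $T\setminus Z$ for every $Z\subseteq W\cup E$ with $|Z|<r$. We assume that $G$ itself satisfies every request. A cheapest solution for one request is a minimum-cost flow, and can be found in polynomial time.

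\paragraph{Assumptions on $G$.}
For \gsndp we put $n=|V|+|E|$. Appendix~\ref{sec:double} shows that we may assume $c_e\in[1,n^3]$, at the loss of a constant factor. When we apply Theorem~\ref{thm:round}, we first subdivide every edge $e$, and give both halves the cost $c_e$ and the value $x_e$. We buy $e$ whenever either half is bought. The resulting graph is simple and has $n$ vertices, and edge failures become vertex failures.

\paragraph{Notation.}
Let $\ell=\lceil\log_2 n\rceil$. The length of a path is its cost, and $d_H$ denotes distance in a graph $H$. The depth of a rooted subtree of $G$ is the largest length of a path to its root.

\paragraph{Tree Embeddings.}
We use one external result.

\begin{theorem}[\cite{FRT04}]\label{thm:frt}
Let $H$ be a connected graph with $\mathrm{poly}(n)$ vertices and edge costs in $[1,\mathrm{poly}(n)]$. In polynomial time one can sample a rooted edge-weighted tree $\mathcal T$ with $O(\ell)$ layers and leaf set $V(H)$ such that $\E[d_{\mathcal T}(u,v)]=O(\ell)\cdot d_H(u,v)$ for all $u,v$. Every node is labeled by a vertex of $H$, and each leaf by itself. Each tree edge is at least as long as the distance in $H$ between the labels of its ends.
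\end{theorem}

\section{Warmup: Rounding Without Failures}\label{sec:warmup}

Let $\hG$ be a graph with $\mathrm{poly}(n)$ vertices and edge costs $\hc_e\in[1,\mathrm{poly}(n)]$. Let $\hx^1\le\hx^2\le\cdots$ be a fixed sequence of capacities on its edges. We describe a procedure that we call a \emph{trial}.

Apply Theorem~\ref{thm:frt} to each component of $\hG$. Let $M$ be the total number of tree nodes, let $d=O(\ell)$ bound the number of layers, and put $J=\lceil\log_2(4M)\rceil$. For a non-root node $g$, let $z_g$ be the current total capacity of the edges of $\hG$ whose tree path uses the parent edge of $g$.

For a node $w$ and $q\in\{0,\dots,J\}$, define values $\zeta$ on the subtree of $w$. Put $\zeta_w=1$. For $g$ below $w$, take the minimum of $1$ and of $2^qz_{g'}$ over all $g'\ne w$ on the path from $w$ to $g$. Round this down to the set $\{0,2^{-J},2^{-J+1},\dots,1\}$ to get $\zeta_g$.

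\begin{algorithm}[H]
\caption{\textsc{Trial}}\label{alg:trial}
\begin{algorithmic}[1]
\State Activate each pair $(w,q)$ independently with probability $2^{-q}$.
\State Create two \emph{runs} for each active pair. Each run draws a uniform $\xi_g\in(0,1]$ for every $g$ below $w$.
\For{each new vector $\hx^t$ and each run}
\State Select $w$. Going down, select $g$ if its parent $g'$ is selected and $\xi_g\le\zeta_g/\zeta_{g'}$.
\State For each selected $g\neq w$, buy a shortest path between the labels of $g$ and its parent.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:trial}
By time $t$, a trial has expected cost $O(\ell^5)\cdot\hc^\top\hx^t$. If $\hx^t$ admits a flow of value $1/2$ between two fixed disjoint vertex sets, then the trial has connected these sets with probability $\Omega(1/\ell^2)$.
\end{lemma}

\begin{proof}
Condition on the trees. At any fixed time, a run selects $g$ with probability $\zeta_g\le 2^qz_g$. Whether it does so depends only on its fixed coins and on the values $\zeta$ on the path from $w$ to $g$. These values never decrease, so they form $O(dJ)$ different vectors over time. Hence the run has selected $g$ by time $t$ with probability at most $O(dJ)\cdot2^qz_g$, with $z_g$ taken at time $t$. Multiplying by $2^{-q}$ and summing over the $O(dJ)$ relevant pairs $(w,q)$ gives $O(\ell^4)z_g$. The cost bound follows from Theorem~\ref{thm:frt}.

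For the second claim, call the sets $A$ and $B$. Replace each flow path by the tree path between its ends. The resulting flow respects the capacities $z$. Let $\phi_w$ be the amount of flow on tree paths whose top node is $w$. The nodes with $\phi_w\ge1/(4M)$ carry at least $1/4$ in total. Fix such a node, and choose $q$ with $2^{-q}\le\phi_w<2^{1-q}$.

Divide the $A$-halves of the paths with top node $w$ by $\phi_w$. This gives a unit flow from $w$ down to $A$. Discard the flow into leaves that receive less than $1/(2M)$, and let $\psi_g$ be the remaining flow through $g$. Then $\psi_w\ge1/2$, and $\psi_g\le2\zeta_g$ for every $g$. In a run for $(w,q)$, let $X$ be the sum of $\psi_a/\zeta_a$ over the selected leaves $a$ with $\psi_a>0$. Then $\E X=\psi_w$. Writing $a\wedge a'$ for the lowest common ancestor,
\[
\E X^2=\sum_{a,a'}\frac{\psi_a\psi_{a'}}{\zeta_{a\wedge a'}}
\le\sum_a\psi_a\sum_{g\text{ on the }w\text{--}a\text{ path}}\frac{\psi_g}{\zeta_g}\le 2d\cdot\E X .
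\]
So the run reaches $A$ with probability at least $(\E X)^2/\E X^2\ge1/(4d)$. Independently, the other run reaches $B$ with probability at least $1/(4d)$. Thus $w$ connects $A$ to $B$ with probability $\Omega(\phi_w/d^2)$. Different nodes $w$ use independent coins, and the claim follows.
\end{proof}

\section{Rounding Under Vertex Failures}\label{sec:failures}

We now prove Theorem~\ref{thm:round}.

\subsection{Regions and Spines}

A \emph{region} is a set $R\subseteq V$ together with a rooted tree in $G[R]$, called its \emph{spine}. The next lemma is proved in Appendix~\ref{sec:deferred}.

\begin{lemma}\label{lem:regions}
Given $X\subseteq V$ and $\rho>0$, one can compute in polynomial time a set $X'\subseteq V$ with $|X'|\le|X|/2$ and a family of regions such that:
\begin{enumerate}
\item[(a)] For each $a\in X\setminus X'$, some region contains the ball of radius $\rho$ around $a$ in $G-X'$. The spine of this region contains every vertex of $X$ in that ball.
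\item[(b)] Every spine has maximum degree $O(\ell)$ and depth $O(\rho\ell)$.
\item[(c)] Every vertex lies in $O(\ell)$ regions.
\end{enumerate}
\end{lemma}

The \emph{scales} are $\lambda=1,2,4,\dots,2^{4\ell}$. The top scale is at least the length of any simple path. For each scale $\lambda$, put $X_0=V$, and apply the lemma to $X_i$ with $\rho=2\lambda$ to obtain $X_{i+1}$. The sets become empty after $O(\ell)$ steps. The \emph{level} of $v$ at scale $\lambda$ is the largest $i$ with $v\in X_i$.

Suppose $u$ has level at most $i$. Let $B_i^\lambda(u)$ be the ball of radius $\lambda$ around $u$ in the subgraph induced by the vertices of level at most $i$. If this ball contains a vertex $a$ of level $i$, then it lies within distance $2\lambda$ of $a$ in $G-X_{i+1}$. In that case, property (a) lets us fix a region $R_i^\lambda(u)$ of scale $\lambda$ such that
\begin{equation}\label{eq:region}
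B_i^\lambda(u)\subseteq R_i^\lambda(u),\quad\text{and every level-$i$ vertex of $B_i^\lambda(u)$ is on the spine of $R_i^\lambda(u)$.}
\end{equation}
We keep all regions of all scales and levels as distinct objects. We also add each singleton $\{v\}$ as a region. Every vertex then lies in at most $\Delta=O(\ell^3)$ regions.

\subsection{The Algorithm}

The algorithm has three components.

\paragraph{Stems and legs.}
A \emph{stem} $(a,R)$ is the path in the spine of $R$ from a vertex $a$ to the root. A \emph{type} is a triple $\theta=(\lambda,h,i)$, where $\lambda$ is a scale, $i$ is a level and $-1\le h<i$. There are $O(\ell^3)$ types.

A vertex $a$ is a \emph{$\theta$-anchor} of $u$ if, at scale $\lambda$, it has level $i$ and there is a $u$--$a$ path of length at most $\lambda$ whose vertices other than $a$ have level at most $h$. We fix one such path and call it the \emph{access path}. For $h=-1$, the only possible anchor is $u$ itself. By \eqref{eq:region}, $a$ is on the spine of $R_i^\lambda(u)$. The \emph{leg} $(u,\theta,a)$ is the access path followed by the stem $(a,R_i^\lambda(u))$. Its length is $O(\lambda\ell)$.

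\paragraph{Loads.}
For each orientation $e=(u,v)$ of an edge and each type $\theta$ of scale $\lambda$, define the \emph{mass}
\[
\mu(e,\theta)=x_e\cdot\min(1,\,2c_e/\lambda),
\]
where $x$ is the current vector. As this mass grows, we assign the increments to $\theta$-anchors of $u$. Let $y(e,\theta,a)$ be the total assigned to $a$. The \emph{load} of a stem is the sum of $y(e,\theta,a)$ over all triples whose leg ends with that stem.

Loads are capped at $\gamma=1/(2f\Delta)$, and a stem with load $\gamma$ is \emph{saturated}. We assign each increment deterministically to anchors with unsaturated stems, splitting it if necessary. If no such anchor is left, the rest stays unassigned.

\paragraph{The auxiliary graph.}
The graph $\hG$ has a separate copy of $G[R]$ for every region $R$. The copy of an edge $e$ has cost $c_e$ and capacity $x_e$. We attach two kinds of pendant edges to the copy of $G[R]$, for each oriented edge $e=(u,v)$ of $G$. Each pendant ends in a new vertex, its \emph{tip}.
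\begin{itemize}
\item If $u\in R$, attach a \emph{plain pendant} at $u$. It represents $e$, and has cost $c_e$ and capacity $x_e$.
\item At each endpoint of $e$ that lies in $R$, attach a \emph{leg pendant} for every leg $(u,\theta,a)$. It represents $e$ together with this leg. Its cost is $c_e$ plus the length of the leg, and its capacity is $y(e,\theta,a)$.
\end{itemize}
The graph $\hG$ and its costs $\hc$ are fixed. Its capacities $\hx$ are deterministic and never decrease.

\begin{algorithm}[H]
\caption{\textsc{FaultTolerantRounding}}\label{alg:round}
\begin{algorithmic}[1]
\For{each new vector $x^t$}
\State Assign the new mass, and buy every saturated stem.
\State Start new independent trials on $\hG$ until there are $K_t=\lceil C\ell^2(f\ell^4+\log(t+1))\rceil$.
\State Pass $\hx^t$ to all trials. For each edge of $\hG$ they buy, buy the edges of $G$ it represents.
\EndFor
\end{algorithmic}
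\end{algorithm}

Here $C$ is a sufficiently large constant.

\subsection{The Analysis}

Fix a time $t$, and drop it from the notation.

\begin{lemma}\label{lem:cost}
The saturated stems cost $O(f\ell^7)\cdot c^\top x$, and $\hc^\top\hx=O(\ell^7)\cdot c^\top x$.
\end{lemma}

\begin{proof}
For one type of scale $\lambda$, the total mass is at most $4c^\top x/\lambda$. Each unit of mass contributes at most $1/\gamma$ saturated stems, each of length $O(\lambda\ell)$. Summing over the $O(\ell^3)$ types gives $O(\ell^4/\gamma)\cdot c^\top x=O(f\ell^7)\cdot c^\top x$.

For fixed $e$, $\theta$ and point of attachment, the leg pendants contribute at most $\mu(e,\theta)(c_e+O(\lambda\ell))=O(\ell)\cdot c_ex_e$ to $\hc^\top\hx$. There are at most $2\Delta$ points of attachment and $O(\ell^3)$ types. The other edges of $\hG$ contribute $O(\Delta)\cdot c^\top x$.
\end{proof}

Now fix $S$, $T$ and a set $Z$ of at most $f$ vertices. A region is \emph{dirty} if it meets $Z$, and \emph{clean} otherwise.

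Consider a stem $(a,R)$ with $a\notin Z$ and $R$ dirty. Its \emph{port} is its last vertex before the first vertex of $Z$, or the root if the stem avoids $Z$. Every port is the root of a dirty region's spine or a spine-neighbor of a vertex in $Z$. So there are $O(f\Delta\ell)=O(f\ell^4)$ ports.

Color each port red or blue, arbitrarily. We extend the coloring in three steps.
\begin{itemize}
\item A vertex $a\notin Z$ is a \emph{station} if $a\in S\cup T$, or if some stem $(a,R)$ with $R$ dirty is saturated. Stations in $S$ are red and stations in $T$ are blue. Any other station takes the color of the port of one such stem.
\item A leg is \emph{safe} if its access path, including the anchor, avoids $Z$ and the region of its stem is dirty. A safe leg takes the color of its stem's port.
\item In $\hG$ we color vertices only in the components of clean regions. A copy of a station takes its color. The tip of a plain pendant for $(u,v)$ takes the color of $v$ if $v$ is a station. The tip of a leg pendant takes the color of its leg if the leg is safe and both ends of its edge $e$ are outside $Z$.
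\end{itemize}
The red and blue sets of $\hG$ are disjoint, and they do not depend on the coins of the trials.

\begin{lemma}\label{lem:sound}
Suppose that for every coloring of the ports, the trials have connected a red vertex of $\hG$ to a blue one. Then $F-Z$ contains an $S$--$T$ path.
\end{lemma}

\begin{proof}
Suppose not. Let $L$ be the set of vertices reachable from $S\setminus Z$ in $F-Z$, and color a port red exactly when it is in $L$. Saturated stems are bought, so a station is red exactly when it is in $L$.

Take a bought simple path from red to blue in $\hG$. Apart from pendants at its ends, it lies in the copy of a clean region, so that part represents a path in $F-Z$. A pendant at either end represents bought edges that join this part, avoiding $Z$, to a station or port of the tip's color. So $F-Z$ joins a vertex in $L$ to a vertex outside $L$, a contradiction.
\end{proof}

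The main step is to show that the trials have a flow to round.

\begin{lemma}\label{lem:flow}
If $x$ admits a unit $S$--$T$ flow in $G-Z$, then for every coloring, $\hx$ admits a flow of value $1/2$ from the red to the blue vertices of $\hG$.
\end{lemma}

\begin{proof}
Decompose the flow into simple paths and draw one, $P$, with probability equal to its flow. Orient it from $S$ to $T$. Each edge $e$ lies on $P$ with probability at most $x_e$. With probability at least $1/2$ we will turn $P$ into a red--blue path of $\hG$. Each edge of $\hG$ will be used with probability at most its capacity, which proves the lemma.

\emph{Critical scales.} Deleting the stations splits $P$ into subpaths, which we call \emph{stretches}. Call a vertex $u$ of a stretch \emph{$\lambda$-critical} if the stretch has a subpath starting at $u$, in either direction, such that
\[
\text{its length is at most $\lambda$, and its largest level $i$ at scale $\lambda$ has $R_i^\lambda(u)$ dirty.}
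\]
Let $\lambda(u)$ be the least scale at which $u$ is critical, or $\infty$ if there is none.

Suppose $\lambda=\lambda(u)$ is finite. Choose such a subpath with $i$ as small as possible, and end it at its first vertex $a^*$ of level $i$. Let $h<i$ be the largest level before $a^*$, with $h=-1$ if $a^*=u$. Put $\theta(u)=(\lambda,h,i)$. We need two facts.
\begin{enumerate}
\item[(i)] \emph{Every leg $(u,\theta(u),a)$ with $a\notin Z$ is safe.} The region $R_i^\lambda(u)$ of its stem is dirty. If $h=-1$, the access path is the single vertex $u$. Otherwise $R_h^\lambda(u)$ is clean, by the minimality of $i$. By \eqref{eq:region}, it contains the access path except for $a$.
\item[(ii)] \emph{For each $e=(u,v)$, all of the mass $\mu(e,\theta(u))$ is assigned.} The vertex $a^*$ is a $\theta(u)$-anchor of $u$. It is not a station, so its stem is unsaturated now, and was unsaturated at all earlier times.
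\end{enumerate}

\emph{Breaks.} Give each edge $e=(u,v)$ of a stretch the weight $c_e/\lambda(u)$. Lay these weights out in order as adjacent half-open intervals on the real line. Shift the lattice $\frac12\mathbb Z$ uniformly at random, and call $e$ a \emph{break} if its interval contains a lattice point. Then $e$ is a break with probability $\min(1,2c_e/\lambda(u))$. Moreover, any run of consecutive edges without a break has total weight less than $1/2$.

For each break $e=(u,v)$, choose an anchor $a$ with probability $y(e,\theta(u),a)/\mu(e,\theta(u))$. By (ii), these probabilities sum to one. Over all random choices, including that of $P$, for each fixed $(e,\theta,a)$ we have
\begin{equation}\label{eq:use}
\Pr[e\text{ is a break with type }\theta\text{ and anchor }a]\le x_e\min(1,2c_e/\lambda)\cdot\frac{y(e,\theta,a)}{\mu(e,\theta)}=y(e,\theta,a).
\end{equation}
At most $f\Delta$ stems start in $Z$, and each has load at most $\gamma$. So the probability that some chosen anchor lies in $Z$ is at most $f\Delta\gamma=1/2$. In that event we give up. Otherwise all chosen legs are safe by (i), and we give each break the color of its leg.

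\emph{The pieces lie in clean regions.} Deleting the breaks splits each stretch into \emph{pieces}. A piece with one vertex is itself a clean region. For a longer piece $\sigma$, let $u$ maximize $\lambda(u)$ among the tails of its edges.

If $\lambda(u)=\infty$, let $\lambda$ be the top scale. Otherwise the weight bound shows that $\sigma$ has length less than $\lambda(u)/2$. This length is at least $1$, so $\lambda=\lambda(u)/2$ is a scale. In both cases $\sigma$ has length at most $\lambda$, and $u$ is not $\lambda$-critical. Let $i$ be the largest level on $\sigma$ at scale $\lambda$. The part of $\sigma$ from $u$ to a vertex of level $i$ shows that $R_i^\lambda(u)$ is clean. By \eqref{eq:region}, this region contains $\sigma$.

\emph{The red--blue path.} The stations and breaks of $P$ form a sequence that begins with a red item and ends with a blue one. Take two consecutive items of different colors.

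If they are adjacent stations $a$ and $a'$, use the plain pendant for $(a,a')$ in the clean region $\{a\}$. Otherwise a single piece $\sigma$ lies between them. Take the copy of $\sigma$ in a clean region, and extend it at each end by a pendant. For a station, use the plain pendant leading to it. For a break, use the leg pendant of that break and its chosen leg.

This is a red--blue path in $\hG$. It uses a copy of $e$, or a plain pendant for $e$, only if $e$ is on $P$. It uses each leg pendant with probability at most its capacity, by \eqref{eq:use}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
By Lemmas~\ref{lem:trial} and~\ref{lem:cost}, the expected cost is
\[
O(f\ell^7+K_t\cdot\ell^5\cdot\ell^7)\cdot c^\top x^t=O(f\log^{18}(n+t))\cdot c^\top x^t .
\]
Fix $S$ and $T$. There are at most $(n+1)^f\cdot2^{O(f\ell^4)}$ choices of $Z$ and a coloring of its ports. Consider a choice for which $x^t$ admits a unit $S$--$T$ flow in $G-Z$. By Lemmas~\ref{lem:flow} and~\ref{lem:trial}, all trials fail to connect red to blue with probability at most $\exp(-\Omega(K_t/\ell^2))$. For large $C$, the union bound over all choices is at most $(t+1)^{-2}$. Lemma~\ref{lem:sound} then gives the second claim. All objects in the algorithm have polynomial size and can be computed in polynomial time.
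\end{proof}

\section{Online Group Connectivity}\label{sec:online}

We prove Theorems~\ref{thm:main} and~\ref{thm:slack} together. Fix $\eps\in[0,1)$, where $\eps=0$ is the exact problem.

\subsection{The Algorithm}

We maintain one fractional solution $x$, and one copy of the rounding for each range of requirements. Let $\mathcal A_j$ be Algorithm~\ref{alg:round} on the subdivided graph with $f=2^{j+1}$, and put $s_j=\max(1,\eps2^j)$. For a request $(S,T,W,r)$, a \emph{cut} is a subset of $W\cup E$ that meets all $S$--$T$ paths. A vertex of $W$ has capacity $1$, and an edge $e$ has capacity $\min(1,x_e)$.

\begin{algorithm}[H]
\caption{\textsc{OnlineGroupSNDP}}\label{alg:online}
\begin{algorithmic}[1]
\State Set $x_e\gets n^{-4}$ for all $e\in E$.
\For{each request $(S,T,W,r)$}
\While{a minimum cut has capacity less than $r$}
\State Let $D$ be the set of edges in this cut with $x_e<1$.
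\State Set $x_e\gets x_e(1+1/c_e)$ for all $e\in D$.
\EndWhile
\State Let $j=\lfloor\log_2r\rfloor$. Pass $x/s_j$ to $\mathcal A_j$, and buy what it buys.
\If{the request has fewer than $\lceil(1-\eps)r\rceil$ paths}
\State Buy a cheapest solution for this request alone. \label{line:backup}
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{The Analysis}

Let $F^*$ be an optimal solution for the full requirements, and let $\opt=c(F^*)$.

\begin{lemma}\label{lem:lp}
The while loop runs polynomially many times, and $c^\top x=O(\ell)\cdot\opt$.
\end{lemma}

\begin{proof}
In one iteration, the cut consists of $D$ and some number $b$ of elements of capacity $1$. So $x(D)<r-b$. At most $b$ of the $r$ paths in $F^*$ meet those $b$ elements, and hence $|F^*\cap D|\ge r-b$. The iteration raises $c^\top x$ by $x(D)$, which is less than the number of edges of $F^*$ that it updates.

An edge is updated only while $x_e<1$, and $(1+1/c_e)^{c_e}\ge2$. So it is updated $O(c_e\ell)$ times. Therefore both the number of iterations and the total increase of $c^\top x$ are $O(\ell)\cdot\opt$. Finally, $c^\top x\le1\le\opt\le n^4$ at the start.
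\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:slack}]
Line~\ref{line:backup} guarantees feasibility. The vector $x$ is a deterministic function of the requests, so Theorem~\ref{thm:round} applies to each $\mathcal A_j$.

After the while loop, there is an $S$--$T$ flow of value $r$ that respects the capacities above. Let $Z\subseteq W\cup E$ have fewer than $\lceil(1-\eps)r\rceil=r-\lfloor\eps r\rfloor$ elements, so that $|Z|\le 2^{j+1}$. Each element of $Z$ carries at most one unit of flow. So the flow that avoids $Z$ has value at least $\lfloor\eps r\rfloor+1\ge s_j$, and $x/s_j$ admits a unit flow in $G-Z$.

By Theorem~\ref{thm:round} and Menger's theorem, the $t$-th request handled by $\mathcal A_j$ reaches line~\ref{line:backup} with probability at most $(t+1)^{-2}$. That line costs at most $\opt$, so its total expected cost is $O(\ell)\cdot\opt$.

By Theorem~\ref{thm:round} and Lemma~\ref{lem:lp}, the copy $\mathcal A_j$ has expected cost $O(2^j/s_j)\cdot\log^{19}N\cdot\opt$. Sum over $j\le\log_2k$. For $\eps=0$, we have $\sum_j2^j/s_j\le2k$. For $\eps>0$, each term $2^j/s_j$ is at most $1/\eps$, and there are $O(\log N)$ terms because $k\le|E|$.
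\end{proof}

\section{Conclusion}

For group connectivity with edge costs, vertex failures cost only a factor $k\cdot\mathrm{polylog}$, offline or online. The factor $k$ can be traded for an arbitrarily small loss in connectivity.

Three questions remain. The power of the logarithm is surely far from the truth. Our theorems do not cover the variant in which all paths of a request must end at one vertex of the group. They also do not cover vertex costs, where a polynomial-time polylogarithmic approximation for groups is not known even for $k=1$.

\appendix

\section{Deferred Proofs}\label{sec:deferred}

\begin{proof}[Proof of Lemma~\ref{lem:regions}]
Let $p=\ell+1$. Every vertex has a counter, initially zero. Throughout, $X'$ is the set of vertices whose counter has reached $4p$. Let $B(a)$ be the ball of radius $\rho$ around $a$ in the current graph $G-X'$, taken to be empty if $a\in X'$. These balls only shrink.

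At first all vertices of $X$ are \emph{pending}. We run phases until none is. A phase starts with $Y$ equal to the pending set and with $U=\emptyset$. The set $U$ will collect the regions of the phase, and $H$ denotes the current graph $G-X'-U$. We maintain the invariant
\begin{equation}\label{eq:inv}
B(y)\cap U=\emptyset\qquad\text{for all }y\in Y .
\end{equation}

\emph{Growing a tree.} The operation $\mathrm{Grow}(Q,A,\delta)$ extends a rooted tree $Q$ to a tree $Q'$. Start with $Q'=Q$. While some $a\in A\setminus V(Q')$ has $d_H(a,V(Q))\le\delta$, take a shortest path in $H$ from $a$ to $V(Q)$. Add to $Q'$ the part of this path up to its first vertex $w$ in $Q'$, and increment the counter of $w$.

During the operation, each vertex $v$ of $Q'$ that is still in $H$ satisfies $d_{Q'}(v,V(Q))\le d_H(v,V(Q))$. For a new vertex this follows from the same inequality for $w$, because we use a shortest path. It remains true when $H$ shrinks. Hence the depth grows by at most $\delta$.

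\emph{A phase.} While $Y\neq\emptyset$, pick $y\in Y$. If $y\in X'$, remove it from $Y$ and from the pending set. Otherwise do the following.
\begin{enumerate}
\item Put $Q_0=\{y\}$. Compute $Q_{j+1}=\mathrm{Grow}(Q_j,Y,2\rho)$ for $j=0,1,\dots$, and stop at the first $j$ with $|Y\cap V(Q_{j+1})|\le2|Y\cap V(Q_j)|$.
\item Let $R=V(Q_j)\cup\{v: d_H(v,V(Q_j))\le\rho\}$.
\item Let the spine of $R$ be $\mathrm{Grow}(Q_j,X,\rho)$, which lies in $G[R]$. The extra part of $Q_{j+1}$ is discarded, but its counter increments are kept.
\item Remove $Y\cap V(Q_j)$ from the pending set, remove $V(Q_{j+1})$ from $Y$, and add $R$ to $U$.
\end{enumerate}

To check \eqref{eq:inv}, let $y'\in Y\setminus V(Q_{j+1})$. At step 2 the ball $B(y')$ lies in $H$. If it met $R$, we would have $d_H(y',V(Q_j))\le2\rho$. Then $y'$ would have been added to $Q_{j+1}$, a contradiction.

\emph{Property (a).} Let $a\in X$ be outside the final set $X'$. It stopped being pending as a member of some $Y\cap V(Q_j)$. During steps 2 and 3 its ball lies in $H$, by \eqref{eq:inv}. So $B(a)\subseteq R$, and step 3 puts every vertex of $X\cap B(a)$ on the spine. Both facts remain true as $B(a)$ shrinks.

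\emph{Property (b).} We have $j\le\ell$, so the spine has depth at most $(2\ell+1)\rho$. A vertex enters a tree with degree at most two, and each further edge at that vertex increments its counter. Counters never exceed $4p$, because vertices of $X'$ are not in $H$. So all degrees are at most $4p+2$.

\emph{Property (c).} Each iteration removes at most twice as many vertices from $Y$ as from the pending set. So a phase at least halves the pending set, and there are at most $p$ phases. The regions of one phase are disjoint.

\emph{The size of $X'$.} Each increment in step 1 attaches a vertex of $Y$, which then leaves $Y$. Each increment in step 3 attaches a vertex of $X\cap R$. So a phase makes at most $2|X|$ increments, and $|X'|\le 2p|X|/(4p)=|X|/2$.
\end{proof}

\section{Guess-and-Double}\label{sec:double}

We remove the assumption $c_e\in[1,n^3]$. The \emph{price} of a request is the cost of a cheapest solution for it alone. Requests of price zero are served for free. For the others, let $\beta$ be the largest integer power of $n$ that does not exceed the highest price so far. We restart Algorithm~\ref{alg:online} whenever $\beta$ changes. The restart times depend only on the requests.

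The requests of an epoch with value $\beta$ have price less than $n\beta$. So they can all be served by edges of cost less than $n\beta$, and the optimum of the epoch is at most $\min(\opt,n^2\beta)$. We delete the edges of cost more than $n^2\beta$, which does not change this optimum. We raise all costs below $\beta/n$ to $\beta/n$, which adds at most $\beta$. After scaling, the costs lie in $[1,n^3]$.

The values of $\beta$ are distinct powers of $n$, and the last one is at most $\opt$. Hence
\[
\sum_\beta\bigl(\min(\opt,n^2\beta)+\beta\bigr)=O(\opt),
\]
and the restarts lose only a constant factor.

{\footnotesize
\begin{thebibliography}{CLLZ22}

\bibitem[AAA+06]{AAA06} N. Alon, B. Awerbuch, Y. Azar, N. Buchbinder, and J. Naor. A general approach to online network optimization problems. \emph{ACM Trans. Algorithms}, 2006.

\bibitem[AP90]{AP90} B. Awerbuch and D. Peleg. Sparse partitions. \emph{FOCS}, 1990.

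\bibitem[BN09]{BN09} N. Buchbinder and J. Naor. Online primal-dual algorithms for covering and packing. \emph{Math. Oper. Res.}, 2009.

\bibitem[CCK08]{CCK08} T. Chakraborty, J. Chuzhoy, and S. Khanna. Network design for vertex connectivity. \emph{STOC}, 2008.

\bibitem[CDE+18]{CDE18} P. Chalermsook, S. Das, G. Even, B. Laekhanukit, and D. Vaz. Survivable network design for group connectivity in low-treewidth graphs. \emph{APPROX}, 2018.

\bibitem[CEGS11]{CEGS11} C. Chekuri, G. Even, A. Gupta, and D. Segev. Set connectivity problems in undirected graphs and the directed Steiner network problem. \emph{ACM Trans. Algorithms}, 2011.

\bibitem[CGL15]{CGL15} P. Chalermsook, F. Grandoni, and B. Laekhanukit. On survivable set connectivity. \emph{SODA}, 2015.

\bibitem[CJ24]{CJ24} C. Chekuri and R. Jain. Approximation algorithms for network design in non-uniform fault models. arXiv:2403.15547, 2024.

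\bibitem[CK09]{CK09} J. Chuzhoy and S. Khanna. An $O(k^3\log n)$-approximation algorithm for vertex-connectivity survivable network design. \emph{FOCS}, 2009.

\bibitem[CLLZ22]{CLLZ22} Q. Chen, B. Laekhanukit, C. Liao, and Y. Zhang. Survivable network design revisited: Group-connectivity. \emph{FOCS}, 2022.

\bibitem[DGR21]{DGR21} R. Duan, Y. Gu, and H. Ren. Approximate distance oracles subject to multiple vertex failures. \emph{SODA}, 2021.

\bibitem[DP20]{DP20} R. Duan and S. Pettie. Connectivity oracles for graphs subject to vertex failures. \emph{SIAM J. Comput.}, 2020.

\bibitem[FRT04]{FRT04} J. Fakcharoenphol, S. Rao, and K. Talwar. A tight bound on approximating arbitrary metrics by tree metrics. \emph{J. Comput. Syst. Sci.}, 2004.

\bibitem[GKR00]{GKR00} N. Garg, G. Konjevod, and R. Ravi. A polylogarithmic approximation algorithm for the group Steiner tree problem. \emph{J. Algorithms}, 2000.

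\bibitem[GKR10]{GKR10} A. Gupta, R. Krishnaswamy, and R. Ravi. Tree embeddings for two-edge-connected network design. \emph{SODA}, 2010.

\bibitem[GKR12]{GKR12} A. Gupta, R. Krishnaswamy, and R. Ravi. Online and stochastic survivable network design. \emph{SIAM J. Comput.}, 2012.

\bibitem[GL17]{GL17} F. Grandoni and B. Laekhanukit. Surviving in directed graphs: A quasi-polynomial-time polylogarithmic approximation for two-connected directed Steiner tree. \emph{STOC}, 2017.

\bibitem[HK03]{HK03} E. Halperin and R. Krauthgamer. Polylogarithmic inapproximability. \emph{STOC}, 2003.

\bibitem[HS26]{HS26} M. Hajiaghayi and S. Seddighin. Online survivable network design with arbitrarily small connectivity loss. arXiv:2611.16521, 2026.

\bibitem[KKL04]{KKL04} G. Kortsarz, R. Krauthgamer, and J. R. Lee. Hardness of approximation for vertex-connectivity network design problems. \emph{SIAM J. Comput.}, 2004.

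\bibitem[KKN12]{KKN12} R. Khandekar, G. Kortsarz, and Z. Nutov. Approximating fault-tolerant group-Steiner problems. \emph{Theor. Comput. Sci.}, 2012.

\bibitem[KLLY26]{KLLY26} J. Koutsoutis, J. Lerner, R. Levin, and J. Yu. Stochastic gradient meets randomized rounding: New algorithms for node-weighted Steiner problems. arXiv:2608.06807, 2026.

\bibitem[LMT26]{LMT26} Y. Long, S. Mahabadi, and J. Tarnawski. Online vertex connectivity augmentation. arXiv:2611.15669, 2026.

\bibitem[Lon26]{Lon26} Y. Long. Vertex-failure distance oracles and labeling schemes: Compact and constant-approximate. arXiv:2610.02016, 2026.

\bibitem[NPS11]{NPS11} J. Naor, D. Panigrahi, and M. Singh. Online node-weighted Steiner tree and related problems. \emph{FOCS}, 2011.

\bibitem[PPP24]{PPP24} M. Parter, A. Petruschka, and S. Pettie. Connectivity labeling and routing with multiple vertex failures. \emph{STOC}, 2024.

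\end{thebibliography}
}
\end{document}
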